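\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{g_{\mathrm{rd}}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Riem}{Riem}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\ind}{ind}

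\begin{document}

\title[Moduli spaces of positively curved metrics]
{Higher homotopy groups of the moduli space of\\ positively curved metrics on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the quotient of the space of metrics of positive sectional curvature by the full diffeomorphism group can have non-trivial higher homotopy groups. For the sphere $S^n$, with $n\ge16$ divisible by four, its $k$-th homotopy group at the round metric has infinite rank for $k=6$ and for every $k\ge18$. The classes come from surgery along a circle, performed in families. They remain non-zero in the moduli space of all metrics, where we detect them by means of two-dimensional maximal tori of $\Diff(S^n)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
For a closed manifold $M$ let $\Riem(M)$ be the space of Riemannian metrics with the $C^\infty$-topology. We write $\M(M)=\Riem(M)/\Diff(M)$ for the moduli space, and $\M^{\sec>0}(M)$ for the subspace given by metrics of positive sectional curvature. Kreck and Stolz \cite{KS} found manifolds for which $\M^{\sec>0}(M)$ is disconnected. This paper concerns the topology of its components.

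For positive scalar curvature, higher homotopy groups of moduli spaces were first found by Botvinnik, Hanke, Schick and Walsh \cite{BHSW}. They used surgery in families to put fiberwise metrics on nonlinear sphere bundles, and they detected these families by characteristic classes. For spheres this gives classes in the \emph{observer} moduli space, where one divides only by the diffeomorphisms fixing a tangent space. To reach the full moduli space they built special manifolds without circle actions.

Hanke, Schick and Steimle \cite[Introduction]{HSS} then posed the problem of finding higher homotopy groups of spaces and moduli spaces of metrics of positive sectional or Ricci curvature. For the \emph{space} of positively curved metrics this was done in \cite{CSS,KKRW}. Those classes come from orbits of $\Diff(M)$, so they vanish in the moduli space. For \emph{observer} moduli spaces there are results for positive Ricci and intermediate Ricci curvature on spheres \cite{BWW,RW}, and for positive sectional curvature on complex projective spaces \cite{Her}. Tuschmann and Wiemeler \cite{TW} found higher homotopy groups of full moduli spaces for non-negative curvature, using flat torus factors. For the full moduli space of positive sectional curvature, we know of no earlier example of a non-zero higher homotopy group.

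\subsection{Moduli spaces and tori of isometries}
The difficulty with the full moduli space comes from isometry groups of positive dimension. A rational characteristic class of $M$-bundles descends to the part of $\M(M)$ where the isometry groups are finite, but in general no further. We therefore keep track of the tori which occur.

By a \emph{torus in $\Diff(M)$} we mean a torus acting smoothly and effectively. It is \emph{maximal} if it lies in no larger one. Let $\M_i\subset\M(M)$ consist of the $[g]$ for which $\Isom(g)$ has rank at most $i$. For a torus $T$, let $\M_{(T)}$ consist of the $[g]$ for which the maximal tori of $\Isom(g)$ are conjugate to $T$ in $\Diff(M)$.

\begin{lemma}\label{lem:strata}
The sets $\M_i$ are open. If $\dim T=i+1$, then $\M_i\cup\M_{(T)}$ is open. If $T$ is maximal in $\Diff(M)$, then $\M_{(T)}$ is closed.
\end{lemma}

\begin{proof}
By Ebin's slice theorem \cite{Ebin}, the isometry group of every metric near $g$ is conjugate to a subgroup of $\Isom(g)$. This gives the first two claims. If $T$ is maximal, then $[g]\notin\M_{(T)}$ means that $\Isom(g)$ contains no conjugate of $T$. This is also an open condition.
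\end{proof}

The space $\M(M)$ is metrizable \cite{Bou}. Throughout, cohomology is \v Cech cohomology with rational coefficients.

\subsection{The results}
Let $\rd$ denote the unit round metric on a sphere. Our main result solves the problem above for the full moduli space of positive sectional curvature.

\begin{theorem}\label{thm:main}
Let $n\ge16$ be divisible by $4$, and let $k\ge18$ or $k\in\{6,10,11,14,15,16\}$. Then the map
\[
\pi_k\bigl(\M^{\sec>0}(S^n),[\rd]\bigr)\otimes\Q\longrightarrow\pi_k\bigl(\M(S^n),[\rd]\bigr)\otimes\Q
\]
has infinite-dimensional image. In particular, $\pi_k(\M^{\sec>0}(S^n),[\rd])$ has infinite rank.
\end{theorem}

Since the classes survive in $\M(S^n)$, they are also non-zero in the moduli space for any weaker curvature condition. The role which manifolds without circle actions play in \cite{BHSW} is taken over by our second result.

\begin{theorem}\label{thm:tori}
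For $n$ as above, $\Diff(S^n)$ contains infinitely many pairwise non-conjugate maximal tori of dimension two, each of which preserves a metric of positive sectional curvature.
\end{theorem}

The plan of the proof is that of \cite{BHSW}: carry out a surgery construction in families, and detect the result by a characteristic class which descends to the moduli space. In Section \ref{sec:surgery} we replace a neighborhood of a circle in $S^n$ by a loop of positively curved disks with a nonlinear circle action. In Section \ref{sec:family} we let the loop vary. The resulting family contains a graph whose vertices have $T^2$-symmetry and whose edges have $S^1$-symmetry. In Section \ref{sec:moduli} we show that the tori at the vertices are maximal. Each edge then determines a class of degree two with support in $\M_0$. Its products with powers of the first Pontryagin class extend by zero to $\M(S^n)$, and they detect our family.

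\begin{remark}
The curvature estimate in Proposition \ref{prop:path} is an adaptation of the one by which He, Liu and Yau \cite{HLY} obtained positive curvature on all homotopy $7$-spheres. Their method was extended to general representations by Galaz-Garc\'ia \cite{GG} and to compact families by Liu, Liu and Yau \cite{LLY}. We need a path of metrics on one sphere, and we include a proof in that form. The underlying quotient construction comes from \cite{DPR,Spe}. The vanishing argument in Lemma \ref{lem:vanish} is that of Atiyah and Hirzebruch \cite{AH}, twisted by a line bundle as in the work of Petrie \cite{Pet} and Hattori \cite{Hat}.
\end{remark}

\section{Positively curved surgery in twisted families}\label{sec:surgery}

From now on $n=4q+4$ with $q\ge3$, and $r=2q+1$. Let $G$ be the group of unit quaternions and $U\subset G$ the group of unit complex numbers. Writing $\HH=\C\oplus\C\mathbf j$, we set
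\[
W=\R\oplus\C\oplus\HH^q=\R\oplus\C^r,
\]
with coordinates $(z,w_1,\dots,w_r)$. The group $G$ acts on $\HH^q$ by left multiplication and trivially on $\R\oplus\C$. Let $B$ be the unit ball and $S(W)$ the unit sphere. The fixed set of $G$ in $S(W)$ is a sphere $S^2$, whose complement is $\mathring D^3\times S^{4q-1}$.

\subsection{The construction of a single disk}

\begin{lemma}\label{lem:gauge}
There is a smooth map $a\colon S(W)\to G$ with $a(gx)=ga(x)g^{-1}$ which equals $1$ near $S^2\cup\{z\le\frac12\}$ and has degree $d\ne0$ on the disks $\mathring D^3\times\{v\}$.
\end{lemma}

\begin{proof}
Let $\mathcal G_j$ be the group of maps $S^{4j+3}\to G$ with this equivariance. It is the gauge group of the Hopf bundle over $\HH P^j$, and $\mathcal G_0=G$. The restriction $\mathcal G_j\to\mathcal G_{j-1}$ is a fibration with fiber $\Omega^{4j}S^3$, and $\pi_{4j+2}(S^3)$ is finite. Hence $\pi_3\mathcal G_{q-1}\to\pi_3G$ is non-zero. Represent a class with non-zero image by a smooth family supported in a small ball in $\mathring D^3\cap\{z>\frac12\}$.
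\end{proof}

We fix $a$ and put $\phi(x)=a(x)^{-1}x$. This is a $G$-equivariant diffeomorphism of $S(W)$, with inverse $x\mapsto a(x)x$.

\begin{proposition}\label{prop:path}
There is a smooth path $g_s$, $s\in[0,1]$, of $G$-invariant metrics of positive sectional curvature on $S(W)$ with $g_0=\phi^*\rd$ and $g_1=\rd$.
\end{proposition}

\begin{proof}
On the principal right $G$-bundle $S(W)\times G$ consider the free left action $g\star(x,u)=(gx,gu)$, with orbit map $(x,u)\mapsto u^{-1}x$. Let $\bar g$ be an invariant metric and $\varrho>0$ an invariant function on $S(W)$, and let $\omega$ be a $\star$-invariant connection. Then
\[
\hat g=\bar g+\varrho^2|\omega|^2
\]
descends to a $G$-invariant metric $g(\omega)$ on the orbit space $S(W)$. By O'Neill's formula, $g(\omega)$ is positively curved if $\hat g$ is positively curved on all planes orthogonal to the $\star$-orbits.

The gauge transformation $\Psi(x,u)=(x,a(x)u)$ commutes with $\star$ and induces $\phi$. Put $\omega_0=u^{-1}du$ and $\omega_s=(1-s)\omega_0+s\Psi^*\omega_0$. Then $g(\omega_1)=\phi^*g(\omega_0)$, and $\omega_s=\omega_0$ over $\{z\le\frac12\}$.

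We now choose $\bar g$ and $\varrho$. Let $\Lambda\ge1$ and $b=32\Lambda$. Take a smooth function $H$ on $[-1,1]$ with $H''\le0$, with $H'=b$ on $[-1,0]$, and with $H'=1$ on $[\frac12,1]$. Let $\bar g$ be induced by the embedding $(z,w)\mapsto(H(z),w)$. Put $\Xi=(z^2+(1-z^2)H'^2)^{1/2}$. The principal curvatures along the meridians and along the level sets of $z$ are
\[
\kappa_1=\bigl(H'-z(1-z^2)H''\bigr)/\Xi^3>0,\qquad \kappa_j=H'/\Xi>0\quad(j\ge2).
\]
In a principal frame, the height function $H$ has the diagonal Hessian with entries $-z\kappa_i/\Xi$. Set
\[
\varrho=\eps+\Lambda\eps^3H .
\]
We shall fix $\Lambda$ first and then take $\eps$ small. In particular, $\eps/2\le\varrho\le2\eps$ and $|d\varrho|\le\eps^2$.

\emph{The region $z\ge\frac12$.} Here $\bar g=\rd$ and $-\varrho^{-1}\Hess\varrho\ge\frac14\Lambda\eps^2\rd$. Let $\Omega$ be the curvature of $\omega_s$, and put $\langle\Omega_\xi X,Y\rangle=\langle\Omega(X,Y),\xi\rangle$. For horizontal lifts $X,Y$ and fundamental fields $\xi^\#,\eta^\#$, Koszul's formula gives
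\begin{gather*}
\nabla_XY=\bar\nabla_XY-\tfrac12\Omega(X,Y)^\#,\qquad
\nabla_{\xi^\#}\eta^\#=\tfrac12[\xi,\eta]^\#-\varrho\langle\xi,\eta\rangle\nabla\varrho,\\
\nabla_X\xi^\#=\nabla_{\xi^\#}X=\varrho^{-1}(X\varrho)\,\xi^\#+\tfrac12\varrho^2\Omega_\xi X .
\end{gather*}
Identify $\xi\in\operatorname{Im}\HH$ with the vertical vector $\xi^\#/\varrho$, which has the same length. Differentiating, we obtain (compare \cite[Section 3]{HLY})
\begin{align*}
R(X,Y,Y,X)&=\bar R(X,Y,Y,X)-\tfrac34\varrho^2|\Omega(X,Y)|^2,\\
R(X,Y,Z,\xi)&=\tfrac12\varrho\langle(\nabla_Z\Omega)(X,Y),\xi\rangle+O(|d\varrho|),\\
R(X,\xi,\eta,Y)&=-\varrho^{-1}\Hess\varrho(X,Y)\langle\xi,\eta\rangle-\tfrac14\langle\Omega(X,Y),[\xi,\eta]\rangle+O(\varrho^2),\\
R(X,Y,\xi,\eta)&=O(1),\qquad R(X,\xi,\eta,\eta')=O(|d\varrho|),\\
R(\xi,\eta,\eta,\xi)&=\varrho^{-2}(1-|d\varrho|^2)|\xi\wedge\eta|^2 .
\end{align*}
The $O$-terms are tensors whose bounds depend only on $\sup|\Omega|$. For the plane spanned by $X+\xi$ and $Y+\eta$, put
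\[
\alpha_1=|X\wedge Y|,\qquad\alpha_2=\eps\,|X\otimes\eta-Y\otimes\xi|,\qquad\alpha_3=\eps^{-1}|\xi\wedge\eta| .
\]
The bracket term in the third line contributes only a multiple of $\langle\Omega(X,Y),[\xi,\eta]\rangle$, which is $O(\eps\alpha_1\alpha_3)$. So the unnormalized curvature of the plane is at least
\[
\alpha_1^2+(\tfrac14\Lambda-C)\alpha_2^2+\tfrac18\alpha_3^2-C\alpha_1\alpha_2-C\eps(\alpha_1^2+\alpha_2^2+\alpha_3^2),
\]
where $C$ depends only on $a$. We fix $\Lambda=4(C^2+C+1)$. Then this expression is positive for small $\eps$, uniformly in $s$.

\emph{The region $z\le\frac12$.} Here $\hat g$ is a warped product. With components taken in a principal frame, the curvature of the same plane is
\begin{equation}\label{eq:warped}
\bar R(X,Y,Y,X)+\frac{1-|d\varrho|^2}{\varrho^2}|\xi\wedge\eta|^2+\frac{\Lambda\eps^3z}{\varrho\,\Xi}\sum_i\kappa_i|X_i\eta-Y_i\xi|^2 .
\end{equation}
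By right invariance we may work at $u=1$. Let $\iota$ be the map $\xi\mapsto\xi x$. It has norm at most $1$, and its image is tangent to the level set of $z$. The plane is orthogonal to the $\star$-orbit exactly when $\xi=-\iota^*X/\varrho$ and $\eta=-\iota^*Y/\varrho$. In that case $X\wedge Y\ne0$, so \eqref{eq:warped} is positive if $z\ge0$.

Let $z\le0$ and put $\beta_{ij}=X_iY_j-X_jY_i$. Since $\kappa_j=b/\Xi$ for $j\ge2$, we have
\[
|X_i\eta-Y_i\xi|^2\le\varrho^{-2}\sum_{j\ge2}\beta_{ij}^2\le\frac{\Xi}{b\varrho^2}\sum_j\kappa_j\beta_{ij}^2 .
\]
The Gauss equation says $\sum_{i,j}\kappa_i\kappa_j\beta_{ij}^2=2\bar R(X,Y,Y,X)$. So the last term of \eqref{eq:warped} is bounded in absolute value by $16\Lambda/b=\frac12$ times the first. Thus all $g(\omega_s)$ are positively curved.

\emph{The path from $g(\omega_0)$ to $\rd$.} For $\omega_0$, formula \eqref{eq:warped} holds everywhere. It stays positive when we decrease $\Lambda$ to $0$, keeping $b$ fixed. Now $\varrho=\eps$ is constant, and letting $\eps^{-2}\to0$ deforms the quotient metric to $\bar g$ through positively curved metrics. Finally, deform $H$ linearly to $z$. This path, the path $g(\omega_s)$, and the pull-back of the first path by $\phi$ together join $\rd$ to $\phi^*\rd$.
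\end{proof}

Next we turn this path into a disk, by letting the cross-section vary slowly in $\log t$. A similar device is used for Ricci curvature in \cite{CN}. We need the following observation. Given a unit vector $N$, every plane has an orthonormal basis $Y$, $\cos s\,X+\sin s\,N$ with $X,Y,N$ orthonormal. So the curvature is positive if, for all such $X,Y$,
\begin{equation}\label{eq:criterion}
R(X,Y,Y,X)>0,\qquad R(X,Y,Y,N)^2<R(X,Y,Y,X)\,R(N,Y,Y,N).
\end{equation}

Let $f(t)=t(1+t^2)^{-1/4}$. Choose a smooth function $\sigma\colon\R\to[0,1]$ which is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For $\delta>0$ put $s(t)=\sigma(\delta\log t-1)$ and $t_1=e^{2/\delta}+1$. Let $D$ be the disk obtained from $(0,t_1]\times S(W)$ by adding a center, with the chart $(t,x)\mapsto t\phi(x)$. It is a $G$-manifold with $\partial D=S(W)$.

\begin{lemma}\label{lem:disk}
For small $\delta$ and all $\lambda\in[0,1]$, the metric $dt^2+f(t)^2g_{\lambda s(t)}$ on $D$ is smooth and positively curved, and $\Hess t^2>0$.
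\end{lemma}

\begin{proof}
We have $\frac1{2t}\le f'/f\le\frac1t$ and $-f''/f=(6+t^2)/(4(1+t^2)^2)$. For $t\le e^{1/\delta}$ the metric is $dt^2+f^2\rd$ in the given chart, and the claims are clear.

Let $t\ge e^{1/\delta}$, and let $\kappa>0$ be a lower bound for the curvature of all $g_s$. The level sets of $t$ have shape operator $f'/f+\delta t^{-1}E$, where $E$ ranges over a compact smooth family of endomorphism fields which does not depend on $\delta$. This operator is positive for small $\delta$, so $\Hess t^2>0$. With $N=\partial_t$, the Gauss, Codazzi and Riccati equations give
\begin{gather*}
R(X,Y,Y,X)\ge\kappa t^{-1}-Ct^{-2},\qquad|R(X,Y,Y,N)|\le C\delta t^{-3/2},\\
R(N,Y,Y,N)\ge(\tfrac18-C\delta)t^{-2}.
\end{gather*}
Hence \eqref{eq:criterion} holds for small $\delta$.
\end{proof}

We fix such a $\delta$, small enough that also $f'(t_1)^2<\kappa$. Let $g_D$ be the metric for $\lambda=1$. It is $G$-invariant, and it equals $dt^2+f^2\rd$ for $t\ge t_1-1$.

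\subsection{Extension to families}
For a smooth loop $A\colon S^1\to\SO(W)$ we define
\[
M_A=(S^1\times D)\cup(D^2\times S(W)),
\]
where $(\zeta,x)\in S^1\times\partial D$ is glued to $(\zeta,A(\zeta)x)$. If $A$ is null-homotopic, then $M_A\cong\partial(D^2\times D)\cong S^n$. Suppose that $\tau\in S^1$, $\beta\in U$ and $O\in\SO(W)$ satisfy $OA(\zeta)=A'(\tau\zeta)\beta$ for all $\zeta$. Then
\begin{equation}\label{eq:maps}
(\zeta,x)\mapsto(\tau\zeta,\beta x)\ \text{ on }S^1\times D,\qquad(w_0,x)\mapsto(\tau w_0,Ox)\ \text{ on }D^2\times S(W)
\end{equation}
defines a diffeomorphism $M_A\to M_{A'}$. The goal of this section is the following.

\begin{theorem}\label{thm:family}
Let $\mathcal A$ be a compact path-connected set of null-homotopic smooth loops in $\SO(W)$. There are metrics $g_A$ of positive sectional curvature on $M_A$, depending continuously on $A\in\mathcal A$, such that
\begin{enumerate}
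\item the maps \eqref{eq:maps} are isometries whenever $A,A'\in\mathcal A$;
\item all $[g_A]$ lie in the path component of $[\rd]$ in $\M^{\sec>0}(S^n)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By adding a path we may assume that $\mathcal A$ contains the constant loop $1$. Let $\chi(t)$ be a cut-off function supported in $\{t>t_1-1\}$ and equal to $1$ near $t_1$. On $S^1\times D$, with $\zeta=e^{i\theta}$, put
\[
Z=\partial_\theta-\chi(t)\,(A^{-1}\partial_\theta A)x,\qquad h(t)=L-t^2/(4t_1),
\]
where $L$ is large. Define $g_A$ by requiring that it restricts to $g_D$ on the disks and that $Z$ is normal to them, of length $h$.

The flow of $Z$ preserves $t$. In the local trivializations given by this flow, $g_A=g^\theta+h^2d\theta^2$. Here the $g^\theta$ are pull-backs of $g_D$ and do not depend on $L$. The disks have second fundamental form $\partial_\theta g^\theta/2h$. With $N=Z/h$ we obtain
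\begin{gather*}
R(X,Y,Y,X)\ge c-CL^{-2},\qquad|R(X,Y,Y,N)|\le CL^{-1},\\
R(N,Y,Y,N)=-h^{-1}\Hess h(Y,Y)+O(L^{-2})\ge cL^{-1}-CL^{-2},
\end{gather*}
with constants $c,C>0$ which are uniform on $\mathcal A$. We fix $L$ so large that \eqref{eq:criterion} holds.

Near the boundary, in the coordinates $(t,\zeta,A(\zeta)x)$, the metric is
\begin{equation}\label{eq:double}
dt^2+f(t)^2\rd+h(t)^2d\theta^2 .
\end{equation}
Since $f'(t_1)>0$ and $h'(t_1)=-\frac12$, we can extend $f$ and $h$ to an interval $[0,\ell]$, positive in its interior, with the following properties:
\begin{itemize}
\item $f$ is odd at $0$ and even at $\ell$, and $f'(0)=1$;
\item $h$ is even at $0$ and odd at $\ell$, and $h'(\ell)=-1$;
\item $-f''/f$ and $-h''/h$ are positive on $[0,\ell]$.
\end{itemize}
For $t\in[t_1,\ell]$, formula \eqref{eq:double} then defines a smooth metric on $D^2\times S(W)$. Its curvature operator has the positive eigenvalues
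\[
-f''/f,\qquad -h''/h,\qquad (1-f'^2)/f^2,\qquad -f'h'/(fh).
\]
This completes the definition of $g_A$.

The construction commutes with the maps \eqref{eq:maps}, which proves (1). If $A'=A\exp\xi$ is close to $A$, we identify $M_A$ with $M_{A'}$ by applying $\exp(-\chi\xi)$ on the collar of $S^1\times D$. In these local trivializations $g_A$ depends continuously on $A$.

It suffices to prove (2) for $A=1$, where $g_A=dt^2+f^2g_{s(t)}+h^2d\theta^2$. Replace $s(t)$ by $\lambda s(t)$ and let $\lambda$ decrease to $0$. For $t\le t_1$ the curvature stays positive by Lemma \ref{lem:disk}, since $\Hess h<0$. For $t\ge t_1$ it stays positive since $f'^2<\kappa$. At $\lambda=0$ the metric is isometric to \eqref{eq:double} on all of $[0,\ell]$. The conditions listed for $(f,h)$ are convex, they imply positive curvature, and they hold for the round sphere of radius $2\ell/\pi$.
\end{proof}

\section{An equivariant family of positively curved spheres}\label{sec:family}

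For $\mathbf m=(m_1,\dots,m_r)\in\Z^r$ let $\rho_{\mathbf m}(\zeta)\in\SO(W)$ multiply $w_j$ by $\zeta^{m_j}$, and write $M_{\mathbf m}=M_{\rho_{\mathbf m}}$. Formula \eqref{eq:maps}, with $O=\rho_{\mathbf m}(\tau)\beta$, defines an effective action of $T_{\mathbf m}=S^1\times U$ on $M_{\mathbf m}$.

\begin{definition}
We call $\mathbf m$ \emph{separating} if some odd prime divides all $m_j$, and if for every $j$ some prime divides all $m_i$ with $i\ne j$ but does not divide $m_j$.
\end{definition}

In this case $T_{\mathbf m}$ has two fixed points, the \emph{poles} $\{w_0=0,\ z=\pm1\}$. At both of them the weights are
\begin{equation}\label{eq:weights}
(1,0),\quad(m_1,0),\quad(m_2,1),\ \dots,\ (m_r,1).
\end{equation}

Choose distinct odd primes $p_0,\dots,p_r$. For the rest of this section put $P=2p_0\cdots p_r$ and $m_j=P/p_j$. Then $\mathbf m$ is separating and $\rho_{\mathbf m}$ is null-homotopic.

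For $g,g'\in G$, let $\Delta(g,g')\in\SO(W)$ be left multiplication by $g$ on the first summand $\HH$ and by $g'$ on $\HH^{q-1}$. To a loop $\gamma$ in $\cL=C^\infty(S^1,G)$ we assign the null-homotopic loop
\[
A_\gamma(\zeta)=\rho_{\mathbf m}(\zeta)\,\Delta(\gamma(\zeta),1).
\]
The torus $\T=S^1\times U\times U$ acts on $\cL$: the element $(\tau,\alpha,\beta)$ sends $\gamma$ to $\gamma'(\zeta)=\alpha\gamma(\tau^{-1}\zeta)\beta^{-1}$. For $O=\rho_{\mathbf m}(\tau)\Delta(\alpha,\beta)$ we have $OA_\gamma(\zeta)=A_{\gamma'}(\tau\zeta)\beta$. By \eqref{eq:maps}, the manifolds $M_{A_\gamma}$ therefore form a $\T$-equivariant $S^n$-bundle over $\cL$.

The pole $z=1$ is an invariant section of this bundle. Along it, the vertical tangent bundle is given by a fixed representation of $\T$. Let $\bar p\in H^4(B\T)$ be the first Pontryagin class of this representation.

For $N\ge1$ put $I=\{P,2P,\dots,NP\}$ and $J=\{(N+1)P,\dots,2NP\}$. For $\mu\in I$ and $\nu\in J$, consider the path of loops
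\begin{equation}\label{eq:edge}
\gamma(\zeta)=\cos s\;\zeta^{2\mu}+\sin s\;\zeta^{2\nu}\mathbf j,\qquad0\le s\le\pi/2 .
\end{equation}
Its endpoints are fixed by the tori $T_\mu=\{\alpha\beta^{-1}=\tau^{2\mu}\}$ and $T'_\nu=\{\alpha\beta=\tau^{2\nu}\}$. The whole path is fixed by the circle $C_{\mu\nu}=\{(\tau,\tau^{\nu+\mu},\tau^{\nu-\mu})\}$. These groups act on the corresponding fibers, and so they determine conjugacy classes of tori in $\Diff(S^n)$. The class of $C_{\mu\nu}$ does not depend on $s$, because an equivariant bundle over an interval is trivial.

\begin{lemma}\label{lem:distinct}
Each $T_\mu$ and each $T'_\nu$ acts as $T_{\mathbf m'}$ acts on $M_{\mathbf m'}$, for some separating $\mathbf m'$. No $T_\mu$ is conjugate to a $T'_\nu$. The circles $C_{\mu\nu}$ are pairwise non-conjugate.
\end{lemma}

\begin{proof}
At $s=0$ we have $A_\gamma=\rho_{\mathbf m'}$, where $\mathbf m'$ arises from $\mathbf m$ by replacing $(m_2,m_3)$ with $(m_2+2\mu,m_3+2\mu)$. At $s=\pi/2$ we have $A_\gamma=\Delta(\mathbf j,1)\rho_{\mathbf m'}$, where $(m_2,m_3)$ is replaced with $(-m_3-2\nu,-m_2-2\nu)$. The constant factor is removed by a map \eqref{eq:maps}. Both vectors are separating, since $P$ divides $\mu$ and $\nu$.

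The largest absolute value of the determinant of two weights \eqref{eq:weights} is a conjugacy invariant. It is less than $2\mu+P$ for $T_\mu$, and greater than $2\nu\ge2\mu+2P$ for $T'_\nu$.

The rotation numbers of $C_{\mu\nu}$ at its two fixed points are
\[
1,\quad m_1,\quad m_2+\nu+\mu,\quad m_3+\nu+\mu,\quad m_j+\nu-\mu\ \ (j\ge4).
\]
The largest one determines $\nu+\mu$, and their sum then determines $\nu-\mu$.
\end{proof}

Let $\cY_1$ be the $\T$-complex made of the orbits $\T/T_\mu$ and $\T/T'_\nu$, joined by the cylinders $\T/C_{\mu\nu}\times[0,\pi/2]$. Formula \eqref{eq:edge} gives a $\T$-map $\cY_1\to\cL$. The orbit space $\Gamma=\cY_1/\T$ is the complete bipartite graph on $I$ and $J$. For an edge $e$, let $\epsilon_e\in H^1(\Gamma)$ be the class of the cochain dual to $e$. We use the same symbol for its image in $H^1_\T(\cY_1)$.

\begin{lemma}\label{lem:independent}
Let $e_1,\dots,e_l$ be edges with distinct endpoints in $I$. If $N>l+2j$, then the classes $\bar p^{\,j}\epsilon_{e_i}\in H^{4j+1}_\T(\cY_1)$ are linearly independent.
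\end{lemma}

\begin{proof}
This group is the cokernel of the restriction map
\[
\bigoplus_\mu H^{4j}(BT_\mu)\oplus\bigoplus_\nu H^{4j}(BT'_\nu)\longrightarrow\bigoplus_{\mu,\nu}H^{4j}(BC_{\mu\nu})=\Q^I\otimes\Q^J .
\]
In the coordinates $(\tau,\beta)$ on either torus, $C_{\mu\nu}$ has direction $(1,\nu-\mu)$. So the cokernel is $(\Q^I/\mathcal P)\otimes(\Q^J/\mathcal P)$, where $\mathcal P$ denotes the polynomial functions of degree at most $2j$.

The restriction of $\bar p$ to $C_{\mu\nu}$ is the sum of the squared rotation numbers. Hence, for $e=(\mu,\nu)$, the class $\bar p^{\,j}\epsilon_e$ is a non-zero multiple of the product of the indicator functions of $\mu$ and $\nu$. The claim follows because a non-zero element of $\mathcal P$ cannot vanish at $N-l$ points.
\end{proof}

Now fix $k\ge2$ with $k<N$. The space $\cL\simeq S^3\times\Omega S^3$ is simply connected and of finite type. By attaching finitely many free $\T$-cells to $\cY_1$, we obtain a $\T$-complex $\cY$ with an equivariant extension $\cY\to\cL$ whose underlying map is $(k+2)$-connected. The finite complex $\cX=\cY/\T$ is simply connected, because $\cY$ is simply connected and $\T$ is connected. Theorem \ref{thm:family}, applied to the loops coming from $\cY$, gives a map
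\[
\Phi\colon\cX\longrightarrow\M^{\sec>0}(S^n)
\]
into the path component of the round metric.

The action on $\cY\setminus\cY_1$ is free. So $\cX/\Gamma$ is equivalent to the mapping cone of the map of Borel constructions $(\cY_1)_{h\T}\to\cY_{h\T}$. In particular $H^*_\T(\cY,\cY_1)=H^*(\cX,\Gamma)$, and this equals $H^*(\cX)$ in degrees above $2$.

\begin{proposition}\label{prop:X}
For odd $i<k$ the coboundary $\delta\colon H^i_\T(\cY_1)\to H^{i+1}(\cX,\Gamma)$ is injective. The rational Hurewicz map of $\cX$ is onto in degrees $2,\dots,k$.
\end{proposition}

\begin{proof}
Let $c,x,y\in H^2(B\T)$ correspond to the characters $\tau$, $\alpha\beta^{-1}$, $\alpha\beta$. Evaluation at $1\in S^1$ is a $\ker(\tau)$-equivariant map from $\cL$ to the unit sphere of a representation with Euler class $xy$. So $xy$ vanishes in $H^4_{\ker\tau}(\cL)$. By the Gysin sequence, $xy=cu'$ for some $u'\in H^2_\T(\cL)$.

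The fibration $\cL\to\cL_{h\T}\to B\T$ has a Sullivan model $\Q[c,x,y,u]\otimes\Lambda(v)$ with $|u|=2$ and $|v|=3$, in which $u$ is closed. The differential of $v$ is a quadratic form in $c,x,y,u$. It is non-zero because of the relation just found. Hence $H^*_\T(\cL)$ vanishes in odd degrees and has dimension $(i+1)^2$ in degree $2i$. Since $H^*_\T(\cY)=H^*_\T(\cL)$ in degrees up to $k+1$, the first claim follows.

On the edge $(\mu,\nu)$, the classes $c,x,y,u'$ restrict to $1$, $2\mu$, $2\nu$, $4\mu\nu$ times the generator of $H^2(BC_{\mu\nu})$. Their monomials of degree $i$ give all the functions $\mu^{i_1}\nu^{i_2}$ with $i_1,i_2\le i$. For $i<N$ these $(i+1)^2$ functions on $I\times J$ are independent. So $H^*_\T(\cY)\to H^*_\T(\cY_1)$ is injective in degrees up to $k+1$.

Consequently, the composite $\cX\to\cX/\Gamma\to\Sigma(\cY_1)_{h\T}$ is onto in cohomology in these degrees. A suspension is rationally a wedge of spheres. Projecting to a suitable subwedge, we get a map from $\cX$ to a rational wedge of spheres which is an isomorphism on rational homology up to degree $k+1$. Whitehead's theorem gives the second claim.
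\end{proof}

\section{Homotopy groups of the full moduli space}\label{sec:moduli}

The detection of our family rests on the following statement.

\begin{proposition}\label{prop:maximal}
If $\mathbf m$ is separating, then $T_{\mathbf m}$ is a maximal torus in $\Diff(M_{\mathbf m})$.
\end{proposition}

We postpone its proof and first derive the two theorems. Theorem \ref{thm:tori} follows by taking the tori $T'_\nu$, since the determinant invariant in Lemma \ref{lem:distinct} is unbounded on them. For Theorem \ref{thm:main} we write $\M=\M(S^n)$. The next lemma is a version of the descent argument in \cite[Section 4]{BHSW}.

\begin{lemma}\label{lem:p}
There is a class $p\in H^4(\M_0)$ with the following property. For every bundle of Riemannian $n$-spheres with finite isometry groups over a metrizable base, the pull-back of $p$ to the total space is the first Pontryagin class of the vertical tangent bundle.
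\end{lemma}

\begin{proof}
Consider triples $(g,x,\psi)$, where $[g]\in\M_0$, $x\in S^n$, and $\psi\colon(T_xS^n,g)\to\R^{2n}$ is a linear isometric embedding. Let $\mathcal E$ be the space of such triples modulo $\Diff(S^n)$. The images of the $\psi$ form a vector bundle over $\mathcal E$.

The map $\mathcal E\to\M_0$ is proper. Each fiber is the quotient of a closed $(n-1)$-connected manifold by a finite group. By the Vietoris--Begle theorem, $H^4(\M_0)\cong H^4(\mathcal E)$. Let $p$ correspond to the first Pontryagin class of the vector bundle. For a given sphere bundle, the claimed identity holds after pulling back to the bundle of all $\psi$ over its total space. This pull-back is injective on $H^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $e=(\mu,\nu)$ be an edge of $\Gamma$. By Lemmas \ref{lem:strata} and \ref{lem:distinct} and Proposition \ref{prop:maximal}, the set $\M_{(T_\mu)}$ and its complement in $\M\setminus\M_1$ are disjoint closed subsets of $\M$. Choose $\chi'_e\colon\M\to[0,1]$ equal to $1$ near the first and to $0$ near the second. Likewise, $\M_{(C_{\mu\nu})}$ and its complement in $\M_1\setminus\M_0$ are closed in $\M_1$. Choose $\chi_e\colon\M_1\to[0,1]$ equal to $1$ near the first and to $0$ near the second. By Lemma \ref{lem:distinct}, we can give the functions $\chi_e$ disjoint supports in $\M_1$.

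Let $\mathbb D$ be the disk obtained from $[0,1]^2$ by collapsing each of the sides $[0,1]\times\{0\}$ and $[0,1]\times\{1\}$ to a point. Then $(\chi_e,\chi_e')$ extends to a continuous map
\[
\sigma_e\colon\M\longrightarrow\mathbb D,
\]
which sends a neighborhood of $\M\setminus\M_0$ to $\partial\mathbb D$. So the closure $K_e$ of $\sigma_e^{-1}(\mathbb D\setminus\partial\mathbb D)$ in $\M$ lies in $\M_0$. The sets $K_e$ are pairwise disjoint. With $[\mathbb D]$ the generator of $H^2(\mathbb D,\partial\mathbb D)$, we define for $j\ge1$
\[
u_{e,j}=p^j\cup\sigma_e^*[\mathbb D]\ \in\ H^{4j+2}(\M_0,\M_0\setminus K_e)\cong H^{4j+2}(\M,\M\setminus K_e).
\]

We compute $\Phi^*u_{e,j}$. A metric on the edge $e'=(\mu',\nu')$ is invariant under $C_{\mu'\nu'}$. So it lies either in $\M_{(C_{\mu'\nu'})}$ or outside $\M_1$. Hence $\sigma_e\Phi$ maps $e$ into the closed arc $\{\chi_e=1\}$ of $\partial\mathbb D$, and every other edge into the closed arc $\{\chi_e=0\}$. The endpoints of $e$ lie in $\M_{(T_\mu)}$ and $\M_{(T'_\nu)}$. By Lemma \ref{lem:distinct} they go to opposite ends of the arc. Thus $\Gamma\to\partial\mathbb D$ represents $\pm\epsilon_e$, and
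\[
(\sigma_e\Phi)^*[\mathbb D]=\pm\delta\epsilon_e\in H^2(\cX,\Gamma).
\]
Over $\cX\setminus\Gamma$ our family descends to a sphere bundle. Restricting the identity of Lemma \ref{lem:p} to the pole section gives $\Phi^*p=\bar p$ on the neighborhood $\Phi^{-1}(\M_0)$ of $\Phi^{-1}(K_e)$. Since $\delta$ is $H^*(B\T)$-linear, we obtain
\begin{equation}\label{eq:pullback}
\Phi^*u_{e,j}=\pm\delta(\bar p^{\,j}\epsilon_e)\ \in\ H^{4j+2}(\cX).
\end{equation}

Now let $j_1,\dots,j_l\ge1$ be given, with $k_i=4j_i+2\le k$. Take $N>l+k$, and choose edges $e_1,\dots,e_l$ with distinct endpoints in $I$. \v Cech cohomology of metrizable spaces is represented by Eilenberg--Mac\,Lane spaces \cite{Hub}. The classes $u_{e_i,j_i}$ have disjoint supports, so together they give a map
\[
\M\longrightarrow\mathcal K=\bigvee_{i=1}^lK(\Q,k_i).
\]
By \eqref{eq:pullback}, Lemma \ref{lem:independent} and Proposition \ref{prop:X}, the classes $\Phi^*u_{e_i,j_i}$ are linearly independent, and there are elements of $\pi_*(\cX)\otimes\Q$ dual to them.

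The homotopy Lie algebra of $\mathcal K$ is the free product of the one-dimensional Lie algebras of the summands \cite[Section 24]{FHT}. The dual elements map to its generators, modulo Whitehead products. Therefore the composite
\[
\pi_*(\cX)\otimes\Q\to\pi_*\bigl(\M^{\sec>0}(S^n)\bigr)\otimes\Q\to\pi_*(\M)\otimes\Q\to\pi_*(\mathcal K)
\]
is onto in all degrees at least $2$.

For each $k$ in the theorem, $k-1$ is a sum of at most four numbers of the form $4j+1$ with $j\ge1$. Let $j_1,\dots,j_l$ consist of $s$ copies of such a list. Each copy gives an iterated Whitehead product of distinct generators in $\pi_k(\mathcal K)$, and these $s$ products are linearly independent. Since $s$ is arbitrary, the theorem follows.
\end{proof}

We turn to the proof of Proposition \ref{prop:maximal}, which uses an index of circle actions. Call a closed oriented $U$-manifold $\Sigma$ of dimension $4q+3$ \emph{admissible} if the action lifts to a spin structure, the fixed set is a union of $3$-spheres, and the action is free elsewhere.

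Trivialize the complex normal bundle of the fixed set, and replace each $S^3\times D^{4q}$ by $D^4\times S^{4q-1}$. The result is a free $U$-manifold. Its quotient $X$ is a closed spin manifold with an associated complex line bundle $L$. We put
\[
\ind(\Sigma)=\bigl\langle\hat A(X)\exp(2c_1(L)),[X]\bigr\rangle .
\]

A change of trivialization alters this number by the corresponding number of a bundle $\mathbb P(E)\to S^4$, where $E$ has complex rank $2q$. That number is zero by the index theorem for families, because $\mathcal O(\pm2-q)$ has no cohomology on $\C P^{2q-1}$ when $q\ge3$. So $\ind$ is well defined.

Suppose that $V_1,V_2,V_3$ have the same boundary, that their fixed sets are unions of $3$-disks, and that the unions below are admissible. Then
\begin{equation}\label{eq:add}
\ind(V_1\cup-V_2)+\ind(V_2\cup-V_3)=\ind(V_1\cup-V_3).
\end{equation}
Indeed, since $\pi_2\mathrm U(2q)=0$, the trivializations over the disks can be chosen to agree on the boundary. Then \eqref{eq:add} is the usual additivity of characteristic numbers.

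The surgery description in the next proof appears, for $q=3$, in \cite{CDZ}.

\begin{lemma}\label{lem:nonzero}
$\ind(D\cup-B)\ne0$.
\end{lemma}

\begin{proof}
The manifold $D\cup-B$ consists of two linear balls glued by $\phi$, and $\phi$ is the identity near $S^2$. Surgery with the resulting trivialization gives the $S^{4q-1}$-bundle over $S^4$ whose clutching function is the family of gauge transformations $a^{-1}$. This is a principal $G$-bundle over $S^4\times\HH P^{q-1}$. It restricts to the Hopf bundle on the second factor and has Chern number $\pm d$ on the first.

Thus $X$ is the associated $\C P^1$-bundle, with vertical tangent bundle $L^{\pm2}$. The class $c=c_1(L)$ satisfies $c^2=u+d\,v$, for generators $u$ of $H^4(\HH P^{q-1})$ and $v$ of $H^4(S^4)$. The fiber integral of $\exp(2c)\,c/\sinh c$ is $\pm2\cosh c$. Write $u=y^2$ and $w=2\sinh(y/2)$. Then
\[
2\cosh c=2\cosh y+d\,v\,\frac{\sinh y}y,\qquad\hat A(\HH P^{q-1})=\Bigl(\frac yw\Bigr)^{2q}\frac{\sinh y}y .
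\]
Since $\sinh y\,dy=w\,dw$, the index is $\pm d$ times
\[
\operatorname{Res}_{y=0}\frac{\sinh^2y}{y\,w^{2q}}\,dy=\operatorname{Res}_{w=0}\frac{\sinh y}{y}\,\frac{dw}{w^{2q-1}} .
\]
We use $\sinh y/y=\int_0^1\cosh(ty)\,dt$ and the classical expansion
\[
\cosh(ty)=\sum_{i\ge0}\frac{w^{2i}}{(2i)!}\prod_{j=0}^{i-1}(t^2-j^2).
\]
They show that the residue equals $\frac1{(2q-2)!}\int_0^1\prod_{j=0}^{q-2}(t^2-j^2)\,dt$. The integrand has no zero in $(0,1)$.
\end{proof}

\begin{lemma}\label{lem:vanish}
Let $\Sigma$ be admissible, and suppose that the action extends to a two-dimensional torus $T_1\supset U$. Let $W_1=\R\oplus\C_{\lambda_1}\oplus\dots\oplus\C_{\lambda_r}$ be a representation of $T_1$ with finite kernel which extends the action of $U$ on $W$. Assume that
\begin{enumerate}
\item each component of $\Sigma^U$ contains a $T_1$-fixed point with tangent representation $W_1$;
\item if $x\notin\Sigma^U$ has a one-dimensional isotropy group $H$, then $H=\ker\lambda_i$ for some $i\ge2$, and $T_x\Sigma\cong W_1$ as representations of $H$.
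\end{enumerate}
Then $\ind(\Sigma)=0$.
\end{lemma}

\begin{proof}
Write $T_1=U\times S^1$. Then $\lambda_1=(0,b)$ and $\lambda_j=(1,a_j)$ for $j\ge2$. Since the kernel is finite, either $b\ne0$ or the $a_j$ are not all equal.

We first make the surgery equivariant. Smooth circle actions on $S^3$ are linear \cite{Ray}, so each component of $\Sigma^U$ is $S(\R^2\oplus\C_{\lambda_1})$. We claim that its normal bundle is a product with fiber $E=\bigoplus_{j\ge2}\C_{\lambda_j}$. If $b=0$, this holds because complex bundles over $S^3$ are trivial. If $b\ne0$, the bundle is a product over a tube around the fixed circle and over the complementary solid torus. The clutching class lies in $\pi_1\operatorname{Aut}_{\ker\lambda_1}(E)$. It can be removed by changing the first trivialization, because $\operatorname{Aut}_{T_1}(E)$ contains a maximal torus of $\operatorname{Aut}_{\ker\lambda_1}(E)$.

So the surgery can be done $T_1$-equivariantly, and (2) also holds on the new pieces. The circle $S^1$ then acts on $X$ and on $L$. By (2), each fixed component belongs to some $i\ge2$. Its normal rotation numbers are, up to sign, the non-zero numbers among $b$ and the $a_j-a_i$. With a suitable sign convention, $L$ has weight $a_i$ there.

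Let $\bar a$ be the mean of the $2q$ numbers $a_j$. Since $q\ge3$,
\begin{equation}\label{eq:ineq}
2|a_i-\bar a|\le\frac1q\sum_j|a_j-a_i|<\frac12\Bigl(|b|+\sum_j|a_j-a_i|\Bigr).
\end{equation}
The equivariant index $\mathcal I(t)$ of the Dirac operator twisted by $L^2$ is a Laurent polynomial in $t^{1/2}$. By the Lefschetz formula \cite{AS,AH}, it is a sum over the fixed components $F$ of terms
\[
\pm\,t^{2a_i}\int_F\hat A(F)\,e^{2c_1(L)}\prod_l\bigl(t^{n_l/2}e^{x_l/2}-t^{-n_l/2}e^{-x_l/2}\bigr)^{-1}.
\]
Here $n_l$ and $x_l$ are the rotation numbers and the Chern roots of the normal bundle. By \eqref{eq:ineq}, $t^{-2\bar a}\mathcal I(t)$ tends to zero both for real $t\to0^+$ and for $t\to\infty$. Hence $\mathcal I=0$, and $\ind(\Sigma)=\mathcal I(1)=0$.
\end{proof}

We also need a parity statement. It is a special case of a result of Hughes and Swartz \cite{HS}.

\begin{lemma}\label{lem:parity}
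If a compact abelian Lie group $K$ acts unitarily on $\C^m$ with finite kernel, then $H^i_c(\C^m/K)=0$ unless $i\equiv\dim K\pmod2$.
\end{lemma}

\begin{proof}
We may assume that $K$ is a group of diagonal matrices. We may also assume that it is connected, since the diagonal torus acts trivially on cohomology. We use induction on $m$.

If $K$ acts trivially on the last coordinate, the degree shifts by $2$. If $K$ contains the last coordinate circle, the quotient has a factor $[0,\infty)$, and $H_c^*=0$. Otherwise $K$ acts on $\C^{m-1}$ with finite kernel. The complement of $\C^{m-1}/K$ is then $\R\times\C^{m-1}/K'$, where $K'$ is the kernel of the last weight. By induction, both pieces have cohomology of the required parity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:maximal}]
Write $M=M_{\mathbf m}$ and $T=T_{\mathbf m}=S^1\times U$. Suppose that $T$ lies in a three-dimensional torus $T'\subset\Diff(M)$.

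The factor $S^1$ acts freely outside $Y=\{0\}\times S(W)$. As $\mathbf m$ is separating, $Y$ and all the spheres $Y_j=Y\cap\{w_j=0\}$ are fixed sets of finite subgroups of $S^1$. So they are $T'$-invariant. The torus $T'$ fixes the poles. At the pole $z=1$ it acts on the coordinates $w_0,\dots,w_r$ of the tangent space by characters $\lambda_0,\dots,\lambda_r$. Put
\[
W'=\R\oplus\C_{\lambda_1}\oplus\dots\oplus\C_{\lambda_r},\qquad U'=\ker\lambda_0 .
\]
Then $T'=S^1\times U'$. The group $U'$ is a two-dimensional torus containing $U$, and it acts faithfully on $W'$.

Every $T'$-equivariant complex line bundle on $Y$ is a product $Y\times\C_\lambda$. To see this, trivialize it non-equivariantly, and divide the cocycle of the action by its value at the pole. The quotient has a logarithm, and averaging over $T'$ shows that this logarithm is a coboundary.

\emph{Step 1: $U'$ acts on $D$.} Let $\widetilde M$ be the real oriented blow-up of $M$ along $Y$. The action of $T'$ lifts to $\widetilde M$, and $S^1$ acts freely there. The slice $\{\zeta=1\}$ identifies $\widetilde M/S^1$ with $D$, with a collar attached, as a $U$-manifold. Thus the action of $U$ on $D$ extends to $U'$.

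The torus $T'$ acts complex linearly on the normal bundle of $Y$, because it commutes with a scalar of odd prime order. An equivariant trivialization of this bundle identifies $\partial\widetilde M/S^1$ with $Y$ as a $U'$-manifold. This trivialization differs from the standard one by a $T$-invariant map $Y\to\C^*$, which has a $T$-invariant logarithm. So the new identification $\partial D=Y$ is $U$-equivariantly isotopic to the old one, and $\ind(D\cup-B)$ is unchanged.

Let $x\in D\setminus D^U$ have a one-dimensional isotropy group $H\subset U'$. Then $H$ is a circle complementary to $U$. By Smith theory $D^H$ is connected. It contains the poles, so $T_xD\cong W'$ as representations of $H$. If $H$ were different from all $\ker\lambda_i|_{U'}$ with $i\ge2$, then $U$ would act trivially on $D^H$ near a pole, and hence on all of $D^H$. This contradicts the choice of $x$. So condition (2) of Lemma \ref{lem:vanish} holds on $D$.

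\emph{Step 2: a multiple of $Y$ bounds equivariantly.} We construct a compact oriented $T'$-manifold $V$, whose boundary consists of $l\ge1$ copies of $Y$, with the following properties:
\begin{itemize}
\item $V^U$ consists of $l$ disks of dimension $3$, and the action of $U$ lifts to a spin structure;
\item the isotropy group of each point of $V$ occurs in $W'$, and the isotropy representation is the restriction of $W'$.
\end{itemize}
If the kernel of the action of $T'$ on $Y$ is infinite, then $T'$ and $T$ have the same image in $\Diff(Y)$, and we take $V=B$. So assume that the kernel is finite.

Each $Y_j$ is the transverse zero set of an invariant section of an equivariant line bundle with weight $\lambda_j$ at the pole. This section is an equivariant function $f_j\colon Y\to\C_{\lambda_j}$. Let $f_0$ be the average of $z$ over $T'$. On $S^2=Y^U$ the tori $T$ and $T'$ act through the same circle, so $f_0=z$ there. After multiplying $f_1$ by a nowhere vanishing invariant function, we also have $f_1=w_1$ on $S^2$.

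Normalizing $(f_0,\dots,f_r)$ gives an equivariant map $F\colon Y\to S(W')$. It is the identity on $S^2=F^{-1}(S^2)$ and a local diffeomorphism along it. So $F$ is a diffeomorphism over a neighborhood of a small closed invariant tube $Q$ around $S^2$.

For $y\in Y$, let $Y(y)$ be the intersection of those $Y_j$ which contain $y$. The isotropy group $H$ of $F(y)$ acts trivially on $Y(y)$, as one sees at the poles. Hence $H$ is also the isotropy group of $y$. Moreover, $dF_y$ is an isomorphism on the non-trivial isotypical components of $H$, by the transversality of the $f_j$. It follows that there is an invariant map $\psi\colon Y\to\R^m$, zero on $F^{-1}(Q)$, for which
\[
(F,\psi)\colon Y\longrightarrow S(W')\times\R^m
\]
is an embedding. All isotropy groups act trivially on its normal bundle.

The action of $T'$ lifts to the unique spin structure of this normal bundle, and it is trivial over the poles. Every point is joined to a pole inside the fixed set of its isotropy group. So the isotropy groups also act trivially on the spin structure, which therefore descends to $Y/T'$. The Pontryagin--Thom construction now gives an invariant map $S(W')_+\wedge S^m\to M\mathrm{Spin}(m)$.

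We can arrange that over $Q$ this map agrees with the one given by the submanifold $S(W')\times\{0\}$. The two maps then have a difference class in
\[
M\mathrm{Spin}^0\bigl(S(W')/T',\,Q/T'\bigr).
\]
The space $Q/T'$ retracts to an interval. By Lemma \ref{lem:parity}, the reduced rational cohomology of $S(W')/T'$ lies in odd degrees. Rational spin bordism lies in even degrees, so the displayed group is a torsion group. Thus, for large $m$ and some $l\ge1$, the $l$-fold sums of the two maps are invariantly homotopic relative to $Q$.

The action on the target is trivial. So the usual transversality argument, with invariant cut-off functions, makes the homotopy transverse to the zero section. The preimage is an invariant bordism in $S(W')\times\R^m\times[0,1]$ from $l$ copies of $Y$ to $l$ copies of $S(W')$, and it is a product near $S^2$. Its normal bundle, with its spin structure, is pulled back from a space with trivial action. We obtain $V$ by attaching $l$ unit balls of $W'$. The listed properties follow. For the spin structure, note that $U$ lifts to $\mathrm{Spin}(W')$, since its weights have the even sum $2q$.

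\emph{Step 3: the contradiction.} The closed manifolds $lD\cup-V$ and $lB\cup-V$ are admissible. The first carries an action of $U'$, and the second an action of $T$. Both tori act on $W'$ with finite kernel; for $T$ this uses $m_1\ne0$. Each fixed $3$-sphere contains a pole, so condition (1) of Lemma \ref{lem:vanish} holds. Condition (2) holds by Steps 1 and 2. Hence both manifolds have index zero, and \eqref{eq:add} gives
\[
l\cdot\ind(D\cup-B)=\ind(lD\cup-V)-\ind(lB\cup-V)=0 .
\]
This contradicts Lemma \ref{lem:nonzero}.
\end{proof}

\end{document}
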